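\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{A terrace of fingers and the sharp heat transport law\\ in rapidly rotating convection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how large the Nusselt number of a rapidly rotating Rayleigh--B\'enard layer can be at a given reduced Rayleigh number $R=\Ra\,E^{4/3}$. In the limit of zero Ekman number $E$, the best known solutions transport heat at a rate of order $R^{3/2}$, while the best known upper bound, valid at infinite Prandtl number, is of order $R^3$. We show that the exponent $3$ is sharp. For every Prandtl number, and for both no-slip and stress-free plates, we construct steady solutions of the full Boussinesq equations with $\Nus\geq cR^3$ when $E$ is small. At infinite Prandtl number we complement them with the bound $\Nus\le4R^3$ for all solutions. Our solutions are terraces: stacks of families of rising and sinking fingers that become thinner towards the plates. We find them in a limit model with transverse equilibrium and show that they survive the singular perturbation.
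\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{General context}

Convection in a horizontal layer that is heated from below and rotates about the vertical axis is governed by the rotating Boussinesq equations
\begin{align}
\label{eq:B1}
\Pra^{-1}(\partial_tu+u\cdot\nabla u)+E^{-1}e_z\times u+\nabla p&=\Delta u+\Ra\,Te_z,\\
\label{eq:B2}
\operatorname{div}u&=0,\\
\label{eq:B3}
\partial_tT+u\cdot\nabla T&=\Delta T.
\end{align}
The velocity $u$, the pressure $p$ and the temperature $T$ depend on $t$ and on $(x_1,x_2,z)\in\mathbb R^2\times(0,1)$. The parameters are the Rayleigh number $\Ra$, the Ekman number $E$ and the Prandtl number $\Pra\in(0,\infty]$. The main quantity of interest is the Nusselt number $\Nus$, the ratio of the total heat flux to the conductive one.

In planetary interiors $E$ is very small; see the survey~\cite{ES}. Convection then starts at $\Ra\sim E^{-4/3}$ in the form of vertical columns of width $E^{1/3}$~\cite{Cha}. The natural parameter is therefore the reduced Rayleigh number
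\[
R=\Ra\,E^{4/3},
\]
and the rapid rotation limit is $E\to0$ with $R$ fixed. Formally it leads to the non-hydrostatic quasi-geostrophic (NHQG) equations~\cite{JKW}. Two laws have been proposed for large $R$. If the heat flux does not depend on the molecular diffusivities, then $\Nus\sim R^{3/2}$ at fixed $\Pra$~\cite{JKRV}. If the thermal boundary layers are marginally stable, then $\Nus\sim R^3$~\cite{KSA}.

The rigorous results leave the same two exponents apart. Grooms and Whitehead~\cite{GW} proved that $\Nus\le CR^3$ for the NHQG equations at $\Pra=\infty$. In the other direction, these equations have exact steady solutions with a single horizontal wave number~\cite{BZ}. Grooms~\cite{Gr} showed that the best of them reach $R^{3/2}$ and exceed it at most by logarithms; see also the recent study~\cite{HMK}. Thus, for the limit equations at $\Pra=\infty$,
\begin{equation}\label{eq:gap}
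cR^{3/2}\le\sup\Nus\le CR^3,
\end{equation}
where the supremum is taken over all solutions. Less is known for~\eqref{eq:B1}--\eqref{eq:B3}. The upper bounds of~\cite{CHP,Ti}, and the bound of~\cite{PWFG} for a model with Ekman pumping, diverge as $E\to0$ at fixed $R$. We are not aware of any rigorous construction of solutions of~\eqref{eq:B1}--\eqref{eq:B3} with a large Nusselt number in this regime.

Our aim is to close the gap in~\eqref{eq:gap}, both for the limit equations and for the full system.

\subsection{Informal description of the model and main results}

We use an approach that Petrova, Tikhomirov and Efendiev~\cite{PTE} developed for gravitational fingering in porous media. When the distance $l$ between rising and sinking fingers tends to zero, the transverse momentum equation turns into an equilibrium condition, and the resulting model can be solved. Its solution is a \emph{terrace}, an ordered stack of waves that pass through intermediate states. A transversality property then carries the terrace over to the original model for small $l>0$.

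In our problem the distance between the fingers is $l=E^{1/3}$, and the transverse equilibrium is the balance between the pressure and the Coriolis force. For steady flows that do not depend on $x_2$ the limit $l=0$ is the system
\[
-k^{-2}W_k''+k^4W_k=\frac{\Lambda W_k}{1+\sum_mW_m^2},\qquad W_k(0)=W_k(1)=0,\qquad k=1,2,\dots
\]
Here $W_k(z)$ is the amplitude of the fingers of wave number $k$, and $\Lambda=R\,\Nus$. We call it the \emph{geostrophic equilibrium} (GE) model. Fingers of different widths interact in it only through the mean temperature, so they can be stacked.

Theorem~\ref{thm:GE} provides a terrace of about $\log R$ families of fingers. The family of wave number $k$ carries most of the convective flux at a distance of order $k^{-3}$ from the plates. The thinnest family has $k\sim R$, which gives $\Nus\sim R^3$. Our main result, Theorem~\ref{thm:main}, states that the terrace persists for~\eqref{eq:B1}--\eqref{eq:B3} when $E$ is small, and that at $\Pra=\infty$ no solution does better by more than a constant factor.

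Several ingredients have a history. Marginal stability of the mean profile was proposed by Malkus~\cite{Ma}, and marginally stable states with several modes were computed for a quasilinear model in~\cite{OLA}. Nested boundary layers with many wave numbers are due to Busse~\cite{Bu}. For rotating convection they were studied by formal asymptotics, in bounding and mean-field problems, by Chan~\cite{Chan} and by Hunter and Riahi~\cite{HR}. What we add is a proof that such a hierarchy is realized by exact solutions of the equations of motion. Our uniqueness argument is of Brezis--Oswald type~\cite{BO}, and our upper bound adapts~\cite{GW} using the background method~\cite{DC}. The persistence proof in~\cite{PTE} rests on Fenichel theory. Our problem is infinite-dimensional and may be degenerate, so we use the topological degree instead.

Section~\ref{sec:statement} contains the two models, the theorems and an outline of the proofs. Section~\ref{sec:GE} treats the GE model and Section~\ref{sec:full} the Boussinesq model. Section~\ref{sec:disc} lists what remains open. The rescaled equations are derived in Appendix~\ref{ap:der}.

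\section{Problem statement and main result}\label{sec:statement}

\subsection{Rotating Boussinesq model: definition and main theorem}

We consider horizontally periodic solutions of~\eqref{eq:B1}--\eqref{eq:B3} with $T=1$ at $z=0$ and $T=0$ at $z=1$. On both plates we impose one of the conditions
\begin{equation}\label{eq:BC}
\text{(no-slip)}\quad u=0,\qquad\qquad
\text{(stress-free)}\quad u_3=\partial_zu_1=\partial_zu_2=0.
\end{equation}
A bar denotes the horizontal average. Integrals over the layer are averaged in the horizontal variables, and $\|\cdot\|$ is the $L^2$ norm. The Nusselt number is
\[
\Nus=\limsup_{t\to\infty}\frac1t\int_0^t\|\nabla T\|^2\,dt'.
\]
For a steady solution it equals the flux $\overline{u_3T}-\partial_z\overline T$, which does not depend on $z$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,R_0>0$ and a set $\mathcal N\subset[R_0,\infty)$, finite in every bounded interval, such that the following holds for each of the conditions~\eqref{eq:BC}, with $\Ra=RE^{-4/3}$.
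\begin{itemize}
\item[A)] Let $R\in[R_0,\infty)\setminus\mathcal N$ and $\Pra\in(0,\infty]$. There is $E_0=E_0(R,\Pra)>0$ such that for every $E\in(0,E_0)$ the system~\eqref{eq:B1}--\eqref{eq:B3} has a smooth steady solution with
\[
\Nus\geq cR^3=c\,\Ra^3E^4.
\]
It is independent of $x_2$ and has period $2\pi E^{1/3}$ in $x_1$.
\item[B)] Let $R\geq1$ and $\Pra=\infty$. There is $E_0=E_0(R)>0$ such that for every $E\in(0,E_0)$ every smooth three-dimensional solution, with arbitrary horizontal periods, satisfies
\[
\Nus\le4R^3.
\]
\end{itemize}
\end{theorem}

\begin{remark}
At $\Pra=\infty$ the theorem determines the maximal heat transport in the rapid rotation limit up to a constant factor. At every $\Pra$, part A excludes any bound $\Nus\le CR^\gamma$ with $\gamma<3$ that holds for all solutions. In particular, the law $R^{3/2}$ is not an upper bound.
\end{remark}

The solutions of part A have the following form. Put $l=E^{1/3}$, $x=x_1/l$, $\sigma=1/\Pra$, and
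\begin{equation}\label{eq:ansatz}
u=\bigl(-\psi_z,\;l^{-1}V,\;l^{-1}\psi_x\bigr),\qquad
T=1-\frac1R\int_0^zG(z')\,dz'+\frac lR\,\Theta .
\end{equation}
The functions $\psi,V,\Theta$ of $(x,z)$ are $2\pi$-periodic in $x$. The first two are odd in $x$, while $\Theta$ is even and $\overline\Theta=0$. With the notation
\[
\nabla_l=(\partial_x,l\partial_z),\qquad\Delta_l=\partial_x^2+l^2\partial_z^2,\qquad U=(-l\psi_z,\psi_x),
\]
the steady equations become
\begin{align}
\label{eq:S1}
\sigma U\cdot\nabla_l\Delta_l\psi+V_z&=\Delta_l^2\psi+\Theta_x,\\
\label{eq:S2}
\sigma U\cdot\nabla_lV-\psi_z&=\Delta_lV,\\
\label{eq:S3}
U\cdot\nabla_l\Theta+lG'-G\psi_x&=\Delta_l\Theta,\qquad G=\Lambda-\overline{\psi_x\Theta},
\end{align}
where $\Lambda$ is a constant and
\begin{equation}\label{eq:RNu}
\int_0^1G\,dz=R,\qquad\Nus=\Lambda/R .
\end{equation}
On the plates $\psi=\Theta=0$. In addition, $\psi_z=V=0$ in the no-slip case and $\psi_{zz}=V_z=0$ in the stress-free case.

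\subsection{GE model: definition and main theorem}

At $l=0$ the transport terms disappear from~\eqref{eq:S1}--\eqref{eq:S3}. If $\psi=\sqrt2\sum_{k\ge1}W_k(z)\sin kx$, then~\eqref{eq:S2} and~\eqref{eq:S3} give
\[
V=\sqrt2\sum_kk^{-2}W_k'\sin kx,\qquad
\Theta=\sqrt2\,G\sum_kk^{-1}W_k\cos kx,\qquad
\overline{\psi_x\Theta}=G|W|^2,
\]
where $|W|^2=\sum_kW_k^2=\overline{\psi^2}$. Introduce the operators
\[
H_k[G]=-k^{-2}\partial_z^2+k^4-G
\]
on $(0,1)$ with Dirichlet conditions. Equation~\eqref{eq:S1} turns into the \emph{GE equations}
\begin{equation}\label{eq:GE}
H_k[G]W_k=0,\qquad W_k(0)=W_k(1)=0,\qquad G=\frac{\Lambda}{1+|W|^2}.
\end{equation}
The numbers $R$ and $\Nus$ are again given by~\eqref{eq:RNu}. The horizontal Jacobians in the NHQG equations vanish on fields independent of $x_2$, so every solution of~\eqref{eq:GE} is an exact steady NHQG solution, for any Prandtl number.

\begin{definition}
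A solution of~\eqref{eq:GE} is a \textbf{terrace} with wave numbers $k_1<\dots<k_n$ if
\begin{itemize}
\item $W_{k_j}>0$ on $(0,1)$ for $1\le j\le n$, and all other $W_k$ vanish;
\item there are heights $z_1>\dots>z_n$ such that
\begin{equation}\label{eq:dom}
W_{k_j}(z_j)^2>\sum_{i\ne j}W_{k_i}(z_j)^2,\qquad1\le j\le n.
\end{equation}
\end{itemize}
\end{definition}

Condition~\eqref{eq:dom} says that at height $z_j$ the $j$-th family carries more than half of the convective flux.

\begin{theorem}\label{thm:GE}
There are absolute constants $c,R_0>0$ such that for every $R\geq R_0$ the GE equations have a terrace with $\int_0^1G=R$ and $\Nus\geq2cR^3$.
\end{theorem}

Theorem~\ref{thm:GE} already shows that the exponent in the bound of~\cite{GW} is optimal.

\subsection{Scheme of proof of the main theorems}

\begin{itemize}
\item[] \textbf{Step I.} \emph{Terraces of the GE model.} For a geometric sequence of wave numbers we minimize a functional whose critical points solve~\eqref{eq:GE}. At the minimizer the operators $H_k[G]$ with these wave numbers are nonnegative. This bounds $R=\int G$ from above in terms of $\Lambda$ and gives Theorem~\ref{thm:GE}.
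\item[] \textbf{Step II.} \emph{A substitute for transversality.} A wave number that is absent from the terrace may be resonant, so the linearized problem need not be invertible. We show that for generic $R$ the terrace is still an isolated solution, and that it stays isolated under a deformation that removes the resonances.
\item[] \textbf{Step III.} \emph{Persistence.} We write~\eqref{eq:S1}--\eqref{eq:RNu} as a fixed point problem. The energy estimate loses control of vertical derivatives as $l\to0$, but the Coriolis term restores compactness. Hence the degree for small $l$ equals the degree at $l=0$. No expansion of the Ekman layers is needed.
\end{itemize}
The compactness of Step III also gives part B of Theorem~\ref{thm:main}.

\section{Analysis of the GE model}\label{sec:GE}

Throughout this section
\[
M=1000,\qquad k_j=M^j,\qquad d_j=k_j^{-3},\qquad\cK=\{k_1,\dots,k_n\},\qquad\Lambda\geq\Lambda_n:=Mk_n^4 .
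\]

\subsection{Marginal solutions}

We call a solution of~\eqref{eq:GE} \emph{marginal} if $W_k=0$ for $k\notin\cK$, while $W_k\geq0$ and $H_k[G]\geq0$ for $k\in\cK$. The last condition means that
\begin{equation}\label{eq:marg}
\int_0^1G\phi^2\le\int_0^1\bigl(k^{-2}\phi'^2+k^4\phi^2\bigr),\qquad\phi\in H^1_0(0,1),\quad k\in\cK.
\end{equation}

\begin{lemma}\label{lm:exist}
A marginal solution exists.
\end{lemma}
\begin{proof}
The functional
\[
J(W)=\sum_{k\in\cK}\int_0^1\bigl(k^{-2}W_k'^2+k^4W_k^2\bigr)-\Lambda\int_0^1\log(1+|W|^2)
\]
is coercive and weakly lower semicontinuous on $H^1_0(0,1)^n$. It does not change when $W_k$ is replaced by $|W_k|$, so it has a nonnegative minimizer. This minimizer solves~\eqref{eq:GE}. If $W_k\not\equiv0$, then $W_k>0$ on $(0,1)$ by uniqueness for linear ODEs. Hence $W_k$ is the first eigenfunction of $H_k[G]$, and $H_k[G]\geq0$. If $W_k\equiv0$, then~\eqref{eq:marg} expresses that the second variation of $J$ in the $k$-th component is nonnegative.
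\end{proof}

\begin{lemma}\label{lm:terrace}
Every marginal solution is a terrace with wave numbers $k_1,\dots,k_n$, and
\begin{equation}\label{eq:barrier}
W_k(z)^2\le\Lambda k^{-4}\min\bigl\{1,\,9(k^3z)^{5/3}\bigr\}.
\end{equation}
The functions $W_k^2$, $k\in\cK$, are linearly independent.
\end{lemma}
\begin{proof}
Suppose that $W_k\not\equiv0$ and put $Y(s)=k^2\Lambda^{-1/2}W_k(s/k^3)$. Since $G\le\Lambda/W_k^2$,
\[
-Y''+Y\le1/Y\quad\text{on }(0,k^3).
\]
Evaluating at a maximum point gives $Y\le1$. The function $B(s)=3s^{5/6}$ satisfies $-B''=\frac5{12}s^{-7/6}\geq1/B$ on $(0,1]$, and $Y\le B$ at $s=0$ and $s=1$. At a positive maximum of $Y-B$ in $(0,1)$ we would have $-Y''\geq-B''\geq1/B>1/Y$, which is impossible. This proves~\eqref{eq:barrier}.

Apply~\eqref{eq:marg} with $k=k_j$ to the piecewise linear function that equals $1$ on $[d_j,2d_j]$ and vanishes outside $(0,3d_j)$. We get $\int_{d_j}^{2d_j}G\le4k_j$. So there is $z_j\in[d_j,2d_j]$ with $G(z_j)\le4k_j^4$, that is,
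\[
1+|W(z_j)|^2\geq\tfrac14\Lambda k_j^{-4}.
\]
On the other hand, \eqref{eq:barrier} and $\Lambda\geq Mk_j^4$ give
\[
1+\sum_{i\neq j}W_{k_i}(z_j)^2\le\Lambda k_j^{-4}\Bigl(\frac1M+29\sum_{i<j}M^{i-j}+\sum_{i>j}M^{4(j-i)}\Bigr)\le\tfrac1{20}\Lambda k_j^{-4}.
\]
Thus $W_{k_j}(z_j)^2\geq\frac15\Lambda k_j^{-4}$. It follows that $W_{k_j}>0$ on $(0,1)$ and that~\eqref{eq:dom} holds. By~\eqref{eq:dom} the matrix $\bigl(W_{k_i}(z_j)^2\bigr)$ is strictly diagonally dominant, hence invertible.
\end{proof}

We shall twice compare two pairs $(W,G)$ and $(\widehat W,\widehat G)$ that satisfy the last equation of~\eqref{eq:GE} with the same $\Lambda$. Put $g=G-\widehat G$. Since $|W|^2-|\widehat W|^2=-\Lambda g/(G\widehat G)$ and $0<G,\widehat G\le\Lambda$,
\begin{equation}\label{eq:mono1}
\int_0^1g\,\bigl(|W|^2-|\widehat W|^2\bigr)\le-\Lambda^{-1}\|g\|^2 .
\end{equation}
If, for some $k$, we have $H_k[G]W_k=H_k[\widehat G]\widehat W_k=0$ and both operators are nonnegative, then
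\begin{equation}\label{eq:mono2}
\int_0^1g\,\bigl(W_k^2-\widehat W_k^2\bigr)=\langle H_k[\widehat G]W_k,W_k\rangle+\langle H_k[G]\widehat W_k,\widehat W_k\rangle\geq0 .
\end{equation}

\begin{lemma}\label{lm:branch}
The marginal solution $(W^\Lambda,G^\Lambda)$ is unique, symmetric about $z=1/2$, and real-analytic in $\Lambda\geq\Lambda_n$ with values in $H^2$. The linearization of~\eqref{eq:GE} at $W^\Lambda$ in the components $k\in\cK$ is invertible.
\end{lemma}
\begin{proof}
By~\eqref{eq:mono1} and~\eqref{eq:mono2}, two marginal solutions have the same $G$, hence the same $|W|^2$. Their $k$-th components are positive multiples of one eigenfunction, so they coincide by the independence in Lemma~\ref{lm:terrace}. Symmetry follows from uniqueness.

The linearization is a self-adjoint operator with compact resolvent. Its quadratic form is
\[
\sum_{k\in\cK}\langle H_k[G]\phi_k,\phi_k\rangle+\frac2\Lambda\int_0^1G^2\Bigl(\sum_{k\in\cK}W_k\phi_k\Bigr)^2 .
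\]
This vanishes only if $\phi_k=a_kW_k$ and $\sum a_kW_k^2=0$, that is, only if $\phi=0$. The analytic implicit function theorem now gives a local analytic branch of solutions. Since $W_k'\ne0$ at $z=0,1$, their components with $k\in\cK$ stay positive. So these solutions are marginal, and the branch coincides with $W^\Lambda$.
\end{proof}

\subsection{Existence of a terrace with cubic heat transport}

We need a resolvent estimate. If $(k^6-\partial_z^2)y=h$ and $y(0)=y(1)=0$, then
\begin{equation}\label{eq:res}
\|y'\|\le\tfrac12k^{-3}\|h\|,\qquad\|y'\|_\infty^2\le k^{-3}\|h\|^2 .
\end{equation}
Indeed, the sine series gives the first bound and $\|y''\|\le\|h\|$. Since $y'$ vanishes somewhere, $\|y'\|_\infty^2\le2\|y'\|\|y''\|$.

\begin{lemma}\label{lm:R}
The function $R_n(\Lambda)=\int_0^1G^\Lambda$ satisfies
\[
\Bigl(\frac{\Lambda}{4k_n}\Bigr)^{1/3}\le R_n(\Lambda)\le8M^3k_n+2\Lambda k_n^{-3}.
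\]
\end{lemma}
\begin{proof}
In~\eqref{eq:marg} with $k=k_j$ take a trapezoid with ramps of length $d_j$. Let it equal $1$ on $[d_1,1-d_1]$ if $j=1$, and on $[d_j,d_{j-1}]$ if $j\geq2$. In each case the integral of $G$ over this interval is at most $(M^3+3)k_j\le2M^3k_j$. On $[0,d_n]$ use $G\le\Lambda$. The symmetry of $G$ and $\sum_jk_j\le2k_n$ give the upper bound.

Write $R=R_n(\Lambda)$. Apply~\eqref{eq:res} with $h=k^2GW_k$ and use $G|W|^2\le\Lambda$:
\[
\sum_k\|W_k'\|_\infty^2\le k_n\int_0^1G^2|W|^2\le k_n\Lambda R.
\]
Hence $G\geq\Lambda/2$ for $z\le(k_n\Lambda R)^{-1/2}$, and $R\geq\frac\Lambda2\min\{1,(k_n\Lambda R)^{-1/2}\}$. In both cases $R^3\geq\Lambda/(4k_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GE}]
Let $R\geq R_0:=10M^4$ and choose $n\geq1$ such that
\begin{equation}\label{eq:n}
10M^3k_n\le R<10M^4k_n .
\end{equation}
The function $R_n$ is continuous, $R_n(\Lambda_n)\le9M^3k_n$, and $R_n(\Lambda)\to\infty$ as $\Lambda\to\infty$. So $R_n(\Lambda_*)=R$ for some $\Lambda_*>\Lambda_n$. The terrace $W^{\Lambda_*}$ has
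\begin{equation}\label{eq:lower}
\Nus=\frac{\Lambda_*}R\geq\frac{Mk_n^4}R\geq2cR^3,\qquad2c:=M(10M^4)^{-4}.
\end{equation}
\end{proof}

\subsection{Isolation of the terrace}

In the full system every integer wave number can be excited, so we must also control $k\notin\cK$. Let $\phi_k(z;\Lambda)$ solve
\[
\phi_k''=(k^6-k^2G^\Lambda)\phi_k,\qquad\phi_k(0)=0,\quad\phi_k'(0)=1 .
\]
The operator $H_k[G^\Lambda]$ has a kernel exactly when $\phi_k(1;\Lambda)=0$, and the kernel is then spanned by $\phi_k$.

\begin{lemma}\label{lm:indep}
Fix $n$ and $N$. For all $\Lambda$ outside a subset of $(\Lambda_n,\infty)$ with no accumulation point in this interval, the functions $\phi_1^2,\dots,\phi_N^2$ are linearly independent on $(0,1)$.
\end{lemma}
\begin{proof}
Near $z=0$ the functions $W_k$ and $\phi_k$ are analytic and odd. Let $D(\Lambda)$ be the determinant formed by the Taylor coefficients of $z^{2m+2}$ in $\phi_k^2$, for $0\le m<N$ and $1\le k\le N$. It is a polynomial in $\Lambda$ and $W'(0)$, hence analytic in $\Lambda$. It suffices to show that $D(\Lambda)\ne0$ for large $\Lambda$. Constants below may depend on $n$ and $N$.

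The quantity $\sum_k(k^{-2}W_k'^2-k^4W_k^2)+\Lambda\log(1+|W|^2)$ does not depend on $z$. Compare its values at $z=0$ and at $z=1/2$, where $W'=0$. By~\eqref{eq:barrier} we get $|W'(0)|^2\le C\Lambda\log\Lambda$.

Put $\beta=1/\log\Lambda$, $s=z\sqrt{\Lambda\log\Lambda}$ and $\gamma=(1+|W|^2)^{-1}$. Both $W_k$ and $\phi_k$ solve
\begin{equation}\label{eq:wall}
y_{ss}=\beta\bigl(k^6\Lambda^{-1}-k^2\gamma\bigr)y .
\end{equation}
Since $W_s(0)$ is bounded, each Taylor coefficient of the even function $\gamma(s)$ is bounded as $\Lambda\to\infty$. Also $\gamma(0)=1$. Passing to the variable $s$ and normalizing by $y_s(0)=1$ multiplies $D$ by a nonzero factor.

First omit the term $k^6\Lambda^{-1}$ in~\eqref{eq:wall}, keeping the same $\gamma$. The coefficient of $s^{2m+2}$ in $y^2$ is then $P_m(\beta k^2)$, where $P_m$ is a polynomial of degree at most $m$ that does not depend on $k$. Its coefficient of degree $m$ involves only $\gamma(0)$. It is therefore the same as for $\gamma\equiv1$, namely $(-1)^m2^{2m+1}/(2m+2)!\neq0$. Row operations reduce the determinant to a Vandermonde determinant, and it equals $c_N\beta^{N(N-1)/2}$ with $c_N\neq0$.

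Restoring the omitted term changes each of the bounded entries by $O(\Lambda^{-1})$. So the determinant is $c_N(\log\Lambda)^{-N(N-1)/2}+O(\Lambda^{-1})$, which is not zero for large $\Lambda$.
\end{proof}

We can now define the exceptional set. By Lemma~\ref{lm:R},
\[
I_n=\{\Lambda\geq\Lambda_n:\ 10M^3k_n\le R_n(\Lambda)\le10M^4k_n\}
\]
is a compact subset of $(\Lambda_n,\infty)$. Fix an integer $N=N(n)$ with $N^4>1+\max I_n$. We call $\Lambda_*\in I_n$ \emph{regular} if
\begin{itemize}
\item[(i)] $\phi_1^2,\dots,\phi_N^2$ are linearly independent at $\Lambda=\Lambda_*$;
\item[(ii)] for each $k\le N$, the function $\Lambda\mapsto\phi_k(1;\Lambda)$ either vanishes identically or does not vanish at $\Lambda_*$;
\item[(iii)] $R_n'(\Lambda_*)\neq0$.
\end{itemize}
By Lemma~\ref{lm:indep} and analyticity, only finitely many points of $I_n$ are not regular. Let $\mathcal N$ be the union over $n$ of their images under $R_n$. This set is finite in every bounded interval.

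From now on fix $R\in[R_0,\infty)\setminus\mathcal N$, and take $n$ and $\Lambda_*$ from the proof of Theorem~\ref{thm:GE}. Then $\Lambda_*$ is regular. Write $W^*=W^{\Lambda_*}$ and $G^*=G^{\Lambda_*}$. For $\tau\geq0$ put $\tau_k=0$ if $k\in\cK$ and $\tau_k=\tau$ otherwise. Consider the following system for $(W_1,\dots,W_N,\Lambda)$:
\begin{equation}\label{eq:tau}
(H_k[G]+\tau_k)W_k=0\quad(k\le N),\qquad G=\frac\Lambda{1+|W|^2},\qquad\int_0^1G=R .
\end{equation}

\begin{proposition}\label{pr:isol}
There are $\tau_0,r\in(0,1)$ such that, for every $\tau\in[0,\tau_0]$, the only solution of~\eqref{eq:tau} with $\|W-W^*\|+|\Lambda-\Lambda_*|\le r$ is $(W^*,\Lambda_*)$. For $\tau=\tau_0$ the linearization of~\eqref{eq:tau} at this solution is invertible.
\end{proposition}
\begin{proof}
The eigenvalues of $H_k[G^\Lambda]$ are simple and continuous in $\Lambda$. By~(ii), a zero eigenvalue at $\Lambda_*$ remains zero for nearby $\Lambda$. So there is $\tau_0\in(0,1)$ such that $H_k[G^\Lambda]$ has no eigenvalue in $(-2\tau_0,0)$ for $k\le N$ and $\Lambda$ near $\Lambda_*$. For $0\le\tau\le\tau_0$ the operator $A=H_k[G^\Lambda]+\tau$ then has no eigenvalue in $(-\tau_0,0)$. Consequently
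\begin{equation}\label{eq:specgap}
\langle Ay,y\rangle\geq-\tau_0^{-1}\|Ay\|^2,
\end{equation}
and $A$ is invertible if $\tau>0$.

Take a sequence of solutions $(W,\Lambda)$ of~\eqref{eq:tau}, with any values $\tau\in[0,\tau_0]$, that converges to $(W^*,\Lambda_*)$ in $L^2\times\mathbb R$. We must show that it is eventually constant. Since $G\le\Lambda$, it is bounded in $H^2$ and so converges in $C^1$. Hence, far enough along the sequence, $W_k>0$ and $H_k[G]\geq0$ for $k\in\cK$.

Compare $(W,G)$ with the marginal solution $(W^\Lambda,G^\Lambda)$ for the same $\Lambda$, and put $g=G-G^\Lambda$. For $k\in\cK$ we have~\eqref{eq:mono2}. For $k\notin\cK$ we have $(H_k[G^\Lambda]+\tau)W_k=gW_k$, so~\eqref{eq:specgap} gives
\[
\int_0^1gW_k^2\geq-\tau_0^{-1}\|W_k\|_\infty^2\|g\|^2 .
\]
Summing over $k$ and using~\eqref{eq:mono1}, we obtain
\[
\Lambda^{-1}\|g\|^2\le\tau_0^{-1}\|g\|^2\sum_{k\notin\cK}\|W_k\|_\infty^2 .
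\]
The sum on the right tends to zero, so eventually $g=0$. Then $R_n(\Lambda)=R$, and (iii) gives $\Lambda=\Lambda_*$. Thus $G=G^*$ and $|W|^2=|W^*|^2$. Each $W_k$ lies in the kernel of $H_k[G^*]+\tau_k$, so it is a multiple of $\phi_k$, possibly zero. The same is true of $W_k^*$. By~(i), $W_k^2=(W_k^*)^2$ for all $k$, and positivity gives $W=W^*$.

Finally, at $W^*$ the derivative of $G$ with respect to $W_k$ vanishes for $k\notin\cK$. So for $\tau=\tau_0$ the linearization splits into the invertible operators $H_k[G^*]+\tau_0$, $k\notin\cK$, and a block in the variables $((W_k)_{k\in\cK},\Lambda)$. This block is invertible by Lemma~\ref{lm:branch} and~(iii).
\end{proof}

\section{Analysis of the rotating Boussinesq model}\label{sec:full}

\subsection{Fixed point problem. Derivation}

Let $0<l\le1$ and $Q=(\mathbb R/2\pi\mathbb Z)\times(0,1)$. Let $\cX$ be the space of functions in $H^2(Q)\cap H^1_0(Q)$ that are odd in $x$. The sine series shows that on $\cX$
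\[
\|\psi\|\le\|\nabla_l\psi\|\le\|\nabla_l^2\psi\|=\|\Delta_l\psi\| .
\]
Take $\tilde\psi\in\cX$ and $\Lambda>0$, and put $\tilde U=(-l\tilde\psi_z,\tilde\psi_x)$. We solve two linear problems.

First, we find $\Theta\in H^1_0(Q)$, even in $x$ and with $\overline\Theta=0$, such that
\begin{equation}\label{eq:W3}
\int\nabla_l\Theta\cdot\nabla_l\chi+(\tilde U\cdot\nabla_l\Theta)\chi=\int G\tilde\psi_x\chi,\qquad G=\Lambda-\overline{\tilde\psi_x\Theta},
\end{equation}
for all $\chi$ in the same space. Second, we find $(\psi,V)$, odd in $x$, such that
\begin{align}
\label{eq:W1}
\int\Delta_l\psi\,\Delta_l\varphi+\sigma(\tilde U\cdot\nabla_l)\nabla_l\psi\cdot\nabla_l\varphi+V\varphi_z&=\int\Theta\varphi_x,\\
\label{eq:W2}
\int\nabla_lV\cdot\nabla_l\eta+\sigma(\tilde U\cdot\nabla_lV)\eta-\psi_z\eta&=0
\end{align}
for all odd $(\varphi,\eta)$. Both pairs belong to $H^2_0\times H^1_0$ in the no-slip case and to $(H^2\cap H^1_0)\times H^1$ in the stress-free case.

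The transport terms and the pair of Coriolis terms are skew-symmetric. The nonlocal term in~\eqref{eq:W3}, moved to the left, is nonnegative. So both problems have unique solutions by the Lax--Milgram theorem. With $F=\overline{\tilde\psi_x\Theta}$ the energy identities are
\[
\|\nabla_l\Theta\|^2+\|F\|^2=\Lambda\int_0^1F,\qquad\|\Delta_l\psi\|^2+\|\nabla_lV\|^2=\int\Theta\psi_x .
\]
Since $\|\Theta\|\le\|\Theta_x\|$, they imply
\begin{equation}\label{eq:energy}
\|\nabla_l\Theta\|,\quad\|G\|,\quad\|\Delta_l\psi\|,\quad\|\nabla_lV\|\ \le\ \Lambda .
\end{equation}
Define
\[
\cT_l(\tilde\psi,\Lambda)=\Bigl(\psi,\ \Lambda+R-\int_0^1G\Bigr).
\]
For fixed $l$ the solutions depend continuously, in the energy norms, on $(\tilde U,\Lambda)\in L^4\times(0,\infty)$. The embedding $H^1(Q)\subset L^4(Q)$ is compact, so $\cT_l$ is continuous and compact with values in $\cX\times\mathbb R$.

A fixed point of $\cT_l$ is a weak solution of~\eqref{eq:S1}--\eqref{eq:RNu}. Indeed, $\nabla_l\cdot\bigl((U\cdot\nabla_l)\nabla_l\psi\bigr)=U\cdot\nabla_l\Delta_l\psi$, and the horizontal mean of~\eqref{eq:S3} holds by the definition of $G$. By the usual regularity theory for the Stokes and Laplace equations in two variables, this solution is smooth.

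We also need the limit maps. For $\tilde\psi=\sqrt2\sum_k\tilde W_k\sin kx\in L^2(Q)$ put $G=\Lambda/(1+|\tilde W|^2)$. Let $\cT_0(\tilde\psi,\Lambda)$ be given by the same formula as $\cT_l$, where now $\psi$ has the coefficients
\begin{equation}\label{eq:T0}
W_k=(-k^{-2}\partial_z^2+k^4)^{-1}(G\tilde W_k),\qquad W_k(0)=W_k(1)=0.
\end{equation}
Define $\cS^\tau$ in the same way, with $k^4+\tau_k$ in place of $k^4$ for $k\le N$ and with $W_k=0$ for $k>N$. The fixed points of $\cS^\tau$ are the solutions of~\eqref{eq:tau}. The map $\cS^\tau$ is continuous from $L^2\times\mathbb R$ to $\cX\times\mathbb R$ and bounded on bounded sets. As a map of $\cX\times\mathbb R$ into itself it is smooth and compact.

\subsection{Fixed point problem. Singular limit}

The next lemma shows how the Coriolis term controls vertical derivatives, and why the condition $\psi=0$ on the plates survives in the limit.

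\begin{lemma}\label{lm:Z}
Let $k>0$, $0<l\le1$ and $L=k^2-l^2\partial_z^2$. Suppose that $w\in H^2\cap H^1_0(0,1)$ and $v\in W^{2,1}(0,1)$ satisfy $Lv=w'-h$. Assume that $v'=0$ at both endpoints or that $w'=0$ at both endpoints. Put
\[
\cE^2=\|Lw\|^2+k^2\|v\|^2+l^2\|v'\|^2,\qquad Z=w+l^2v' .
\]
Then $Z'=k^2v+h$ and $\|Z-w\|\le l\cE$. Moreover, within distance $l^{3/2}$ of each endpoint there is a point where $|Z|\le2l^{1/4}\cE$.
\end{lemma}
\begin{proof}
The first two claims follow from the definitions. If $v'(0)=0$, then $Z(0)=0$. Suppose that $w'(0)=0$, and let $a=l^{3/2}$. Since
\[
\|Lw\|^2=k^4\|w\|^2+2k^2l^2\|w'\|^2+l^4\|w''\|^2,
\]
we have $\|w\|_{L^2(0,a)}\le a^2\|w''\|\le l\cE$. Hence $\|Z\|_{L^2(0,a)}\le2l\cE$, and $|Z|\le2la^{-1/2}\cE$ at some point of $[0,a]$. The endpoint $z=1$ is treated in the same way.
\end{proof}

\begin{lemma}\label{lm:limit}
Consider a sequence $l\to0$, numbers $\Lambda_l\to\Lambda>0$ and functions $\tilde\psi_l\in\cX$ with $\|\nabla_l\tilde\psi_l\|$ bounded. Let $\psi_l$ be the first component of $\cT_l(\tilde\psi_l,\Lambda_l)$.
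\begin{itemize}
\item[(a)] Along a subsequence, $\psi_l\to\psi$ and $\nabla_l\psi_l\to(\psi_x,0)$ in $L^2$ for some $\psi$.
\item[(b)] If also $\tilde\psi_l\to\tilde\psi$ and $\nabla_l\tilde\psi_l\to(\tilde\psi_x,0)$ in $L^2$, then $\cT_l(\tilde\psi_l,\Lambda_l)\to\cT_0(\tilde\psi,\Lambda)$ in $L^2\times\mathbb R$.
\end{itemize}
\end{lemma}
\begin{proof}
We use the following fact: if $f_l$ and $l\partial_zf_l$ are bounded in $L^2$, then $l\partial_zf_l\rightharpoonup0$.

(a) Fix $k$, and let $w_l,v_l,h_l$ be the coefficients of $\sqrt2\sin kx$ in $\psi_l$, $V_l$ and $\sigma\tilde U_l\cdot\nabla_lV_l$. By~\eqref{eq:W2}, Lemma~\ref{lm:Z} applies to them. In the stress-free case $v_l'=0$ at the endpoints is the natural boundary condition. By~\eqref{eq:energy}, $\cE$ and $\|h_l\|_{L^1}$ are bounded. So $Z_l$ is bounded in $W^{1,1}(0,1)$, and $w_l$ is precompact in $L^2$. Since $\partial_x^2\psi_l$ is bounded in $L^2$, a subsequence satisfies $\psi_l\to\psi$ and $\partial_x\psi_l\to\psi_x$. Finally,
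\[
\|l\partial_z\psi_l\|^2=-\int\psi_l\,l^2\partial_z^2\psi_l\to0,
\]
because $l^2\partial_z^2\psi_l\rightharpoonup0$.

(b) Pass to a subsequence along which (a) holds and $\Theta_l,V_l,G_l$ converge weakly in $L^2$ to $\Theta,V,G$. We have $\tilde U_l\to(0,\tilde\psi_x)$ strongly in $L^2$. Hence, if $f_l$ is $\Theta_l$, $V_l$ or a component of $\nabla_l\psi_l$, the product $\tilde U_l\cdot\nabla_lf_l$ is uniformly integrable and tends to zero weakly in $L^1$. Testing~\eqref{eq:W3}--\eqref{eq:W2} with smooth compactly supported functions gives
\[
-\Theta_{xx}=G\tilde\psi_x,\qquad G=\Lambda-\overline{\tilde\psi_x\Theta},\qquad V_z=\psi_{xxxx}+\Theta_x,\qquad-\psi_z=V_{xx}.
\]
The first two equations give $\Theta_x=-G\tilde\psi$ and $G=\Lambda/(1+|\tilde W|^2)$. The last two then give the differential equation in~\eqref{eq:T0}.

It remains to check the boundary conditions. The derivatives $Z_l'=k^2v_l+h_l$ are uniformly integrable. So the functions $Z_l$ are equicontinuous and converge uniformly to the $k$-th coefficient $W_k$ of $\psi$. The last claim of Lemma~\ref{lm:Z} gives $W_k(0)=W_k(1)=0$. The limit is thus uniquely determined, and the whole sequence converges.
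\end{proof}

\subsection{Persistence of the terrace}

We now prove part A of Theorem~\ref{thm:main}. We use the Leray--Schauder degree~\cite[Chapter~2]{De}. It is invariant under compact homotopies without fixed points on the boundary, and a nonzero degree implies that a fixed point exists. It equals $\pm1$ for a compact $C^1$ map with exactly one fixed point, provided that $1$ is not an eigenvalue of the derivative there.

Let $\psi^*=\sqrt2\sum_kW_k^*\sin kx$, and take $r$ and $\tau_0$ from Proposition~\ref{pr:isol}. Put
\[
\rho(\psi,\Lambda)=\|\psi-\psi^*\|+|\Lambda-\Lambda_*| .
\]
By~\eqref{eq:energy} there is a number $K$, independent of $l\le1$ and $\tau\le\tau_0$, with the following property: on the set $\{\rho\le r\}$, the first components $\psi$ of $\cT_l$ and $\cS^\tau$ satisfy $\|\Delta_l\psi\|\le K-1$. The set
\[
\mathcal O_l=\{(\psi,\Lambda)\in\cX\times\mathbb R:\ \rho(\psi,\Lambda)<r,\ \|\Delta_l\psi\|<K\}
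\]
is bounded and open.

\subsubsection*{Step 1: the degree of the limit map}

By Proposition~\ref{pr:isol}, for $0\le\tau\le\tau_0$ the only fixed point of $\cS^\tau$ in the closure of $\mathcal O_l$ is $(\psi^*,\Lambda_*)\in\mathcal O_l$. It is nondegenerate for $\tau=\tau_0$. Therefore
\[
\deg(I-\cS^0,\mathcal O_l,0)=\deg(I-\cS^{\tau_0},\mathcal O_l,0)=\pm1 .
\]

\subsubsection*{Step 2: no fixed points on the boundary}

We claim that for small $l$ the maps $s\cT_l+(1-s)\cS^0$, $0\le s\le1$, have no fixed points on $\partial\mathcal O_l$. Otherwise there are such fixed points $(\psi_l,\Lambda_l)$ along a sequence $l\to0$, with parameters $s_l\to s$ and with $\Lambda_l\to\Lambda$. By the choice of $K$ they satisfy $\rho(\psi_l,\Lambda_l)=r$.

The first components of $\cS^0(\psi_l,\Lambda_l)$ are bounded in $H^2$, and Lemma~\ref{lm:limit}(a) applies to those of $\cT_l(\psi_l,\Lambda_l)$. So the fixed point equation gives a subsequence with $\psi_l\to\psi$ and $\nabla_l\psi_l\to(\psi_x,0)$ in $L^2$. By Lemma~\ref{lm:limit}(b),
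\[
(\psi,\Lambda)=s\cT_0(\psi,\Lambda)+(1-s)\cS^0(\psi,\Lambda),\qquad\rho(\psi,\Lambda)=r .
\]
For $k>N$ this equation reads $H_k[sG]W_k=0$. Since $G\le\Lambda<\Lambda_*+1<k^4$, it forces $W_k=0$. The remaining components solve~\eqref{eq:tau} with $\tau=0$. This contradicts Proposition~\ref{pr:isol}.

\subsubsection*{Step 3: conclusion}

By Steps 1 and 2, $\cT_l$ has a fixed point $(\psi_l,\Lambda_l)\in\mathcal O_l$ for every small $l$. Through~\eqref{eq:ansatz} it defines a smooth steady solution of~\eqref{eq:B1}--\eqref{eq:B3} with $E=l^3$ and $\Ra=RE^{-4/3}$. By~\eqref{eq:lower},
\[
\Nus=\frac{\Lambda_l}R\geq\frac{\Lambda_*-1}R\geq\frac{\Lambda_*}{2R}\geq cR^3 .
\]
Part A is proved. Since $r$ may be taken arbitrarily small, the solutions can be chosen to converge to the terrace in $L^2$ as $E\to0$. \qed

\subsection{Upper bound at infinite Prandtl number}

We prove part B of Theorem~\ref{thm:main}. Put $\delta=(2R)^{-3}$ and $B=(0,\delta)\cup(1-\delta,1)$. Let $b(z)$ be the continuous function with $b(0)=1$, $b'=-1/(2\delta)$ on $B$, and $b'=0$ elsewhere. Then $\vartheta=T-b$ vanishes on the plates. Multiplying~\eqref{eq:B3} by $2\vartheta$ and integrating gives
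\[
\frac d{dt}\|\vartheta\|^2+\|\nabla T\|^2=\frac1{2\delta}-\|\nabla\vartheta\|^2+\frac1\delta\int_{\{z\in B\}}u_3\vartheta .
\]
Since $1/(2\delta)=4R^3$, it suffices to show that the last term does not exceed $\|\nabla\vartheta\|^2$.

At $\Pra=\infty$ the velocity depends linearly on $\vartheta$, so we may treat each real horizontal Fourier mode separately. The horizontal mean contributes nothing, because $\overline{u_3}=0$. After a horizontal rotation and translation, any other mode has the form $\vartheta=(l/R)\theta(z)\cos kx$ with a real $k>0$. Its velocity is given by~\eqref{eq:ansatz} with $\psi=w(z)\sin kx$ and $V=v(z)\sin kx$. In the notation of Lemma~\ref{lm:Z},
\begin{equation}\label{eq:mode}
L^2w-v'=k\theta,\qquad Lv=w',\qquad\cE^2=k\int_0^1\theta w .
\end{equation}
The amplitude of $u_3$ is $kw/l$, and that of the horizontal gradient of $\vartheta$ is $k\theta/R$. So it is enough to prove that, for all small $l$ and all $k>0$,
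\begin{equation}\label{eq:spectral}
\|w\|_{L^2(B)}\le\frac{\delta k}R\qquad\text{whenever }\|\theta\|=1 .
\end{equation}

\emph{Large $k$.} From $k^4\|w\|^2\le\cE^2\le k\|w\|$ we get $\|w\|\le k^{-3}$ and $\cE\le k^{-1}$. This gives~\eqref{eq:spectral} for $k^4\geq R/\delta$.

\emph{Small $k$.} Lemma~\ref{lm:Z} with $h=0$ gives $\|w\|\le(k+3l^{1/4})\cE$. Hence $\|w\|\le(k+3l^{1/4})^2k$. This gives~\eqref{eq:spectral} when both $k$ and $3l^{1/4}$ are at most $\frac12(\delta/R)^{1/2}$.

\emph{Intermediate $k$.} Suppose that~\eqref{eq:spectral} fails along a sequence $l\to0$. By the previous two cases we may assume that the wave numbers converge to some $k\in(0,\infty)$. We may also assume that $\theta$ and $v$ converge weakly. By Lemma~\ref{lm:Z}, $Z$ is bounded in $H^1$, and along a subsequence $w$ converges in $L^2$ to a function in $H^1_0$. By~\eqref{eq:mode}, the limits satisfy $(k^6-\partial_z^2)w=k^3\theta$ with $\|\theta\|\le1$. Now~\eqref{eq:res} shows that on $B$
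\[
|w|\le\delta^{1/2}\min\{1,(\delta k^3)^{1/2}\}\le\delta^{1/2}(\delta k^3)^{1/3}.
\]
Hence $\|w\|_{L^2(B)}\le\sqrt2\,\delta^{4/3}k=\delta k/(\sqrt2R)$. But the failure of~\eqref{eq:spectral} gives $\|w\|_{L^2(B)}\geq\delta k/R$ in the limit, a contradiction. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Discussions and generalizations}\label{sec:disc}

Three questions are left open.

\textbf{1. Range of validity.} The threshold $E_0(R)$ comes from compactness, and we have no estimate for it. It would be interesting to reach $R\le E^{-\alpha}$ for some $\alpha>0$. The cubic law meets the classical law $\Ra^{1/3}$ at $\alpha=1/6$. We have made no attempt to optimize $c$ and $R_0$, and we expect that the exceptional set $\mathcal N$ can be removed.

\textbf{2. Upper bounds at finite Prandtl number.} Part A holds for every $\Pra$, whereas part B uses the linear relation between velocity and temperature. We do not know whether inertia allows solutions with $\Nus\gg R^3$.

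\textbf{3. Stability of the terraces.} We make no claim that the terraces are dynamically stable, and Theorem~\ref{thm:main} does not contradict the law $R^{3/2}$ observed for turbulent flows in~\cite{JKRV}. It shows that a proof of that law has to single out typical solutions, since no estimate valid for all solutions can give it.

\appendix
\section{Derivation of the rescaled system}\label{ap:der}

For fields of the form~\eqref{eq:ansatz} we have $\operatorname{div}u=0$ and
\[
u\cdot\nabla=l^{-2}U\cdot\nabla_l,\qquad\Delta=l^{-2}\Delta_l,\qquad\partial_{x_1}u_3-\partial_zu_1=l^{-2}\Delta_l\psi .
\]
Also $E^{-1}=l^{-3}$, $\Ra=Rl^{-4}$ and $e_z\times u=(-u_2,u_1,0)$.

The second component of~\eqref{eq:B1}, multiplied by $l^3$, is~\eqref{eq:S2}. Apply $\partial_{x_1}$ to the third component, subtract $\partial_z$ of the first, and multiply by $l^4$. This gives~\eqref{eq:S1}. Conversely, \eqref{eq:S1} allows one to recover the pressure. It is periodic because $\partial_{x_1}p$ is odd in $x_1$.

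Equation~\eqref{eq:B3}, multiplied by $lR$, is the first equation of~\eqref{eq:S3}. Since $\overline{U\cdot\nabla_l\Theta}=l\,\partial_z\overline{\psi_x\Theta}$, its horizontal mean says that $G+\overline{\psi_x\Theta}$ is a constant, which we call $\Lambda$. The heat flux is $\overline{u_3T}-\partial_z\overline T=\Lambda/R$. Finally, the condition $T=0$ at $z=1$ is equivalent to $\int_0^1G=R$.

\end{document}
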